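\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\oB}{\overline B}
\newcommand{\oH}{\overline H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Nonconvex second-order equations under logarithmic mixing]{Stochastic homogenization of nonconvex second-order Hamilton-Jacobi equations under logarithmic mixing}
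\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 35D40, 60K37}
\keywords{stochastic homogenization, nonconvex, viscous Hamilton-Jacobi equation, Isaacs equation, strong mixing, viscosity solution}

\begin{document}

\begin{abstract}
In this paper, we show that second-order Hamilton-Jacobi equations with superlinear Hamiltonians homogenize almost surely, in every dimension $d\geq2$, if the mixing coefficient of the medium across an annulus of radius $r$ is $O((\log r)^{-\kappa})$ with $\kappa>3d$. No convexity, homogeneity or other shape condition is imposed. The diffusion may be degenerate, gradient dependent or of Isaacs type. The logarithmic scale is the correct one: for $\kappa<\frac12$ homogenization can fail, with or without viscosity. Mixing with no rate still gives homogenization along a deterministic subsequence.
\end{abstract}

\maketitle

\section{Introduction}

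\subsection{The problem}
Let $d\geq2$ and let $(\Omega,\cF,\PP)$ be a complete probability space. For $0<\epsilon\leq1$ and a bounded uniformly continuous function $u_0$, we study
\begin{equation}\label{HJe}
\begin{cases}
u^\epsilon_t+F\big(\epsilon D^2u^\epsilon,Du^\epsilon,\frac x\epsilon,\omega\big)=0&(x,t)\in\RR^d\times(0,\infty),\\
u^\epsilon(x,0,\omega)=u_0(x)&x\in\RR^d.
\end{cases}\tag{$\mathrm{HJ}^\epsilon$}
\end{equation}
The operator $F$ is degenerate elliptic, coercive in the gradient and stationary in space. The model case is the viscous equation
\begin{equation}\label{model}
u^\epsilon_t-\epsilon\nu\Delta u^\epsilon+H(Du^\epsilon)+V\big(\tfrac x\epsilon,\omega\big)=0
\end{equation}
with a nonconvex $H$. We say that \eqref{HJe} \emph{homogenizes} if there are a deterministic function $\oH$ and an event of probability one on which, for every $u_0$, the solutions $u^\epsilon$ converge locally uniformly in $\RR^d\times[0,\infty)$ to the solution of
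\begin{equation}\label{HJbar}
\overline u_t+\oH(D\overline u)=0,\qquad \overline u(\cdot,0)=u_0.\tag{$\overline{\mathrm{HJ}}$}
\end{equation}
We ask whether decay of correlations can replace convexity for such equations, and how much decay is needed.

\subsection{Overview}
\subsubsection{The literature}
For convex Hamiltonians, ergodicity of the medium is enough. This is due to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT} for first-order equations, and to Lions and Souganidis \cite{LS} and Kosygina, Rezakhanlou and Varadhan \cite{KRV} for viscous ones. Ergodicity is also enough when $d=1$: see Armstrong, Tran and Yu \cite{ATY1} and Gao \cite{G1} for first-order equations, and Kosygina and Yilmaz \cite{KY}, Davini \cite{D} and Jin \cite{J} for viscous ones. For first-order equations with $d\geq2$, it is enough if the Hamiltonian is quasiconvex \cite{AS}, or is suitably assembled from quasiconvex and quasiconcave pieces \cite{ATY2,QTY,G2}.

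In general it is not enough. Ziliotto \cite{Z} found the first counterexample, and Feldman and Souganidis \cite{FS} produced one from any strict saddle point. Viscous counterexamples were given by Feldman, Fermanian and Ziliotto \cite{FFZ} and, with a quasiconvex Hamiltonian, by Jin \cite{J}. These media rely on structures of arbitrarily large length $r$ that come within distance $r$ of the origin with non-vanishing probability. In the paper from which we start, Gao \cite[Section 1.2.1]{G2} raised the question whether homogenization is restored when correlations vanish at infinity.

The positive results closest to ours assume both a finite range of dependence and a special structure. Armstrong and Cardaliaguet \cite{AC} treat quasilinear second-order equations whose Hamiltonian is positively homogeneous. They state that they do not know how to relax the finite range assumption even to rapidly decaying correlations. For first-order equations, Feldman and Souganidis \cite{FS} treat star-shaped sublevel sets, and Davini, Saona and Ziliotto \cite{DSZ} treat games with oriented dynamics. As far as we know, the literature does not settle \eqref{model} for $\nu>0$, $d\geq2$ and general $H$, even when $V$ has a finite range of dependence.

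\subsubsection{The difficulties and the key ideas}
Without a structural assumption, no subadditive quantity is known to determine $\oH$. The martingale estimates of \cite{AC,FS,DSZ} are not available either, since changing the medium in a bounded set can change the solution at the macroscopic scale. We work instead with the least rate at which a subsolution must rise above a plane of slope $p$ across a ball, and with the corresponding rate of descent for supersolutions. Slopes over balls are a familiar tool for the infinity Laplacian \cite{CEG}. Homogenization follows if, for each $p$, the same one of the two rates stays positive at all large scales.

The first idea is that a path of steepest ascent which gains almost the least possible amount must be almost straight. In a mixing medium, straight paths cannot avoid the places where ascent is faster. A related effect occurs for directed paths in fractal percolation \cite{CPP}. Applied to a maximal family of lower bounds, this gives the desired alternative along \emph{some} sequence of scales.

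The second idea carries the alternative to \emph{all} scales. We run a multiscale induction in which a box contains at most one cluster of defects, as in \cite{DK}. The induction can really fail, but only in one way: a subsolution or a supersolution forms a cone at the defect. The slopes of this cone form a convex body whose boundary consists of slopes of the opposite type. At a larger scale such cones are everywhere, and the whole body changes type. This lowers the number of connected pieces needed to cover the slopes, so it cannot happen if that number is minimal.

The first idea also gives our counterexample. Fast places of density $\mu$ raise the rate by about $\mu^2$, up to logarithms. We insert dilute copies of the segments of \cite{Z,FS,FFZ} and add up these gains over long blocks of scales.

\subsection{The assumptions and main results}
We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $|\cdot|$ for the Euclidean norm of vectors and matrices. The following are in force throughout.
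\begin{enumerate}
\item[(A1)] Structure. With $i,j$ ranging over arbitrary nonempty sets,
\[
F(X,p,x,\omega)=\inf_i\sup_j\big\{-\tr\big(\sigma_{ij}\sigma_{ij}^T(p,x,\omega)X\big)+H_{ij}(p,x,\omega)\big\}.
\]
There are $\gamma>1$ and $C_0\geq1$ such that every $d\times d$ matrix $\sigma=\sigma_{ij}(\cdot,\cdot,\omega)$ and every $H=H_{ij}(\cdot,\cdot,\omega)$ satisfy
\begin{gather*}
|\sigma(p,x)|\leq C_0,\qquad|\sigma(p,x)-\sigma(q,y)|\leq C_0(|p-q|+|x-y|),\\
C_0^{-1}|p|^\gamma-C_0\leq H(p,x)\leq C_0(1+|p|^\gamma),\\
|H(p,x)-H(q,x)|\leq C_0(1+|p|+|q|)^{\gamma-1}|p-q|,\\
|H(p,x)-H(p,y)|\leq C_0(1+|p|^\gamma)|x-y|.
\end{gather*}
\item[(A2)] Stationarity. Each $F(X,p,x,\cdot)$ is measurable, and the law of the field $(X,p,x)\mapsto F(X,p,x+z,\cdot)$ does not depend on $z\in\RR^d$.
\end{enumerate}
Let $\cF(U)$ be the $\sigma$-algebra generated by the variables $F(X,p,x,\cdot)$ with $x\in U$. The mixing coefficient of the medium is
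\[
\alpha(r):=\sup\big\{|\PP[A\cap A']-\PP[A]\PP[A']|:\ A\in\cF(B_r),\ A'\in\cF(\RR^d\setminus B_{2r})\big\},
\]
and our mixing condition is
\begin{equation}\label{M}
\alpha(r)=O\big((\log r)^{-\kappa}\big)\quad\text{as }r\to\infty.\tag{$\mathrm M_\kappa$}
\end{equation}
Under a finite range of dependence, $\alpha(r)=0$ for large $r$.

A solution of \eqref{HJe} means a function, bounded on each $\RR^d\times[0,T]$, whose upper and lower semicontinuous envelopes are a viscosity subsolution and supersolution and equal $u_0$ at $t=0$. Perron's method provides one, and our results apply to all of them. When $F=-\tr(\sigma\sigma^T(x,\omega)X)+H(p,x,\omega)$, the solution is unique and uniformly continuous \cite[Proposition 2.7 and Theorem 2.8]{DKo}.

\begin{theorem}\label{T1}
Let $d\geq2$ and assume (A1), (A2) and \eqref{M} with $\kappa>3d$. Then \eqref{HJe} homogenizes. The effective Hamiltonian is locally Lipschitz and satisfies $C_0^{-1}|p|^\gamma-C_0\leq\oH(p)\leq C_0(1+|p|^\gamma)$. Moreover, for each $p$, the solutions of the discounted problem \eqref{disc} satisfy almost surely
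\begin{equation}\label{reg}
\lim_{\epsilon\to0}\ \sup_{|x|\leq R/\epsilon}\big|\epsilon v_\epsilon(x,p,\omega)+\oH(p)\big|=0\qquad\text{for every }R>0.
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $d\geq2$ and assume (A1), (A2) and $\alpha(r)\to0$. Then the conclusions of Theorem \ref{T1} hold along a deterministic sequence $\epsilon_k\to0$.
\end{theorem}

\begin{theorem}\label{T3}
Let $d\geq2$ and $\nu\geq0$. Let $H(p)$ obey the bounds in (A1) and have a strict saddle at the origin: $H(0)=0$, and there are vectors $\xi_+,\xi_-$ with $\pm H(s\xi_\pm)>0$ for $0<|s|\leq1$. Then there is a bounded, Lipschitz, stationary potential $V$, satisfying \eqref{M} for every $\kappa<\frac12$, such that the solution of \eqref{model} with $u_0=0$ satisfies almost surely
\[
\liminf_{\epsilon\to0}u^\epsilon(0,1,\omega)<0<\limsup_{\epsilon\to0}u^\epsilon(0,1,\omega).
\]
\end{theorem}

\begin{remark}
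Theorem \ref{T3} applies to $H(p)=|p|^4+2p_1^2-2p_2^2$. Thus vanishing correlations alone do not give homogenization, while a large enough power of the logarithm does. We do not determine the critical exponent, which lies in $[\frac12,3d]$, and we obtain no rate of convergence.
\end{remark}

\section{Preliminaries}

We usually omit $\omega$ and write $F[u]=F(D^2u,Du,x)$. Differential inequalities are meant in the viscosity sense. The letters $c,C$ denote positive constants that may change from line to line. If $s\geq1$ and
\begin{equation}\label{XY}
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\leq\mu\begin{pmatrix}I&-I\\-I&I\end{pmatrix},
\end{equation}
then testing \eqref{XY} on the columns of $\sqrt s\,\sigma_{ij}(p,x)$ and $\sigma_{ij}(q,y)$ gives
\begin{multline}\label{str}
sF(X,p,x)-F(Y,q,y)\\
\geq\inf_{i,j}\Big\{sH_{ij}(p,x)-H_{ij}(q,y)-\mu\big|\sqrt s\,\sigma_{ij}(p,x)-\sigma_{ij}(q,y)\big|^2\Big\}.
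\end{multline}
Also, $F$ is uniformly Lipschitz in $X$.

\begin{lemma}\label{comp}
For $\Lambda\geq1$ there is $C_\Lambda$, depending only on $\Lambda,d,\gamma,C_0$, with the following property. Let $r\geq5\Lambda^2$, $0<\eta\leq1$ and $Q=\oB_r(x_0)\times[t_0-r,t_0+r]$. Let $u$ and $v$ be upper and lower semicontinuous on $Q$, with $u_t+F[u]\leq a$ and $v_t+F[v]\geq b$ in its interior. Suppose that one of them is independent of $t$ and $\Lambda$-Lipschitz, and that
\[
u-v\leq(u-v)(x_0,t_0)+\eta r\quad\text{on }Q.
\]
Then $b-a\leq C_\Lambda\eta$.
\end{lemma}

\begin{proof}
The two cases are alike, so let $v$ be the Lipschitz function, and let $(x_0,t_0)=0$. Take a maximum point of
\[
\Phi(x,y,t)=u(x,t)-v(y)-\frac{|x-y|^2}{2\eta}-\frac{8\eta}r(|x|^2+t^2).
\]
Comparing with $y=x$ gives $|x-y|\leq2\Lambda\eta$. The first three terms of $\Phi$ add up to at most $\Phi(0)+\eta r+\Lambda^2\eta/2\leq\Phi(0)+2\eta r$. Hence $|x|^2+t^2\leq r^2/4$, and the maximum is interior. Put $q=(x-y)/\eta$, so that $|q|\leq2\Lambda$. The theorem on sums \cite[Theorem 3.2]{CIL} provides $X,Y$ satisfying \eqref{XY} with $\mu=3/\eta$ and
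\[
\tfrac{16\eta}rt+F\big(X+\tfrac{16\eta}rI,\ q+\tfrac{16\eta}rx,\ x\big)\leq a,\qquad F(Y,q,y)\geq b.
\]
By \eqref{str} with $s=1$, we get $b-a\leq C\eta+C\mu\eta^2\leq C_\Lambda\eta$.
\end{proof}

The next lemma is a global form of the weak Bernstein estimates of \cite{CLP,AT}.

\begin{lemma}\label{lip}
For $p\in\RR^d$ and $\lambda>0$, the equation
\begin{equation}\label{disc}
\lambda v_\lambda+F(D^2v_\lambda,p+Dv_\lambda,x,\omega)=0,\qquad x\in\RR^d,
\end{equation}
has a unique solution $v_\lambda(\cdot,p,\omega)$ with
\begin{equation}\label{bd}
C_0^{-1}|p|^\gamma-C_0\leq-\lambda v_\lambda\leq C_0(1+|p|^\gamma).
\end{equation}
The function $p\cdot x+v_\lambda$ is $\Lambda(p)$-Lipschitz, where $\Lambda(p)\geq|p|$ is a positive integer that depends only on $p,d,\gamma,C_0$ and is locally bounded in $p$.
\end{lemma}

\begin{proof}
The two bounds in \eqref{bd} define a constant supersolution and a constant subsolution. By Perron's method, it suffices to find $L$, locally bounded in $p$, such that $u(x)-v(y)\leq L|x-y|$ for every upper semicontinuous subsolution $u$ and lower semicontinuous supersolution $v$ obeying \eqref{bd}.

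Suppose this fails for a given $L$. Then there is $\theta>0$ such that, for all small $\tau,\eta>0$,
\[
u(x)-v(y)-L\sqrt{|x-y|^2+\tau^2}-\eta\sqrt{1+|x|^2}
\]
has a maximum larger than $\theta$. At a maximum point, put $h=|x-y|$, $l=\sqrt{h^2+\tau^2}$ and $q=p+L(x-y)/l$. Note that $h$ is bounded independently of $\eta$. The theorem on sums gives $X,Y$ satisfying \eqref{XY} with $\mu=3L/l$ and
\[
\lambda u(x)+F(X+O(\eta),q+O(\eta),x)\leq0\leq\lambda v(y)+F(Y,q,y).
\]
Multiply the first inequality by $s=1+\beta h$, where $\beta=C_0(C_0+1)$. With constants independent of $L$ and $\lambda$, we have
\begin{gather*}
s\lambda u(x)-\lambda v(y)\geq\lambda\theta-Ch,\qquad sH_{ij}(q,x)-H_{ij}(q,y)\geq h(|q|^\gamma-C),\\
\mu\big|\sqrt s\,\sigma_{ij}(q,x)-\sigma_{ij}(q,y)\big|^2\leq CLh.
\end{gather*}
So \eqref{str} yields $\lambda\theta+h\big(|q|^\gamma-C(1+L)\big)\leq o(1)$ as $\eta\to0$ with $\tau$ fixed. If $h\geq\tau$, then $|q|\geq L/2-|p|$, and the second term is nonnegative once $L$ is large, because $\gamma>1$. If $h<\tau$, that term is at least $-C(1+L)\tau$. Letting $\eta\to0$ and then $\tau\to0$ gives a contradiction.
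\end{proof}

\section{Some properties of the ascent and descent rates}

\begin{definition}
Let $a\in\RR$ and $\Lambda\in\NN$. For a ball $B$, let $\cU_{a,\Lambda}(B)$ be the set of $\Lambda$-Lipschitz functions on $\oB$ with $F[u]\leq a$ in $B$. Define $\cV_{a,\Lambda}(B)$ in the same way with $F[v]\geq a$. The \emph{ascent rate} and the \emph{descent rate} are
\begin{align*}
E^-_{a,\Lambda}(x,r,p)&:=\inf_{u\in\cU_{a,\Lambda}(B_r(x))}\ \max_{y\in\oB_r(x)}\frac{u(y)-u(x)-p\cdot(y-x)}r,\\
E^+_{a,\Lambda}(x,r,p)&:=\inf_{v\in\cV_{a,\Lambda}(B_r(x))}\ \max_{y\in\oB_r(x)}\frac{v(x)-v(y)+p\cdot(y-x)}r,
\end{align*}
with $\inf\emptyset=+\infty$.
\end{definition}

The rates are nonnegative, $1$-Lipschitz in $p$, and at least $|p|-\Lambda$. They depend only on the medium in $B_r(x)$. By the Arzel\`a-Ascoli theorem and the stability of viscosity inequalities, they are lower semicontinuous in $(F,x,p)$. For the same reason, the events below that assert the existence of a point, a slope or a $\Lambda$-Lipschitz function are countable unions of closed sets of operators. Hence they are measurable.

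\subsection{Two elementary inequalities}
Given $u$ and $p$, put $w(y)=u(y)-p\cdot y$. An \emph{$r$-step} from $x$ is a move to a maximum point of $w$ in $\oB_r(x)$. If this ball lies in the domain of $u$, the step increases $w$ by at least $rE^-_{a,\Lambda}(x,r,p)$. The same holds for $E^+$ with $w(y)=p\cdot y-v(y)$. Taking $\lfloor R/r\rfloor$ steps shows that both rates satisfy
\begin{equation}\label{mono}
E(x,R,p)\geq\frac{\lfloor R/r\rfloor r}R\inf_{y\in B_R(x)}E(y,r,p),\qquad R\geq r.
\end{equation}

Next, for $a<b$, define $\delta_0=\delta_0(b-a,\Lambda)$ by $4\delta_0=\min\{1,(b-a)/(2C_\Lambda)\}$. By Lemma \ref{comp}, if $r\geq5\Lambda^2$, $u\in\cU_{a,\Lambda}(B_r(x))$ and $v\in\cV_{b,\Lambda}(B_r(x))$, then
\begin{equation}\label{sep}
\max_{\oB_r(x)}(u-v)\geq(u-v)(x)+4\delta_0r.
\end{equation}
In particular,
\begin{equation}\label{sum}
E^-_{a,\Lambda}(x,r,p)+E^+_{b,\Lambda}(x,r,p)\geq4\delta_0\qquad\text{for }r\geq5\Lambda^2.
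\end{equation}

\subsection{Improvement of a lower bound}
In this subsection, $E(x,r)$ stands for either rate, with $a,\Lambda,p$ fixed. Let $\rho,\beta\in(0,1]$ and $L\geq\Lambda+|p|$, so that the functions $w$ are $L$-Lipschitz. Fix $\theta$ with $1/\theta\in\NN$ and $6(L+\rho)\theta\leq\beta$. For an integer $m\geq4$ and $r>0$, put
\[
s=m\theta^{-2}r,\qquad t=ms,\qquad g=\frac{\rho r}{3t}=\frac{\rho\theta^2}{3m^2}.
\]
Then $\sqrt{rt}=\theta s$, and $\theta s$, $s$, $t$ are integer multiples of $r$.

\begin{lemma}\label{straight}
Suppose that $E(\cdot,r)\geq\rho-g$ on $\oB_t(x)$. Suppose also that every segment of length $t/2$ starting at $x$ comes within distance $\theta s$ of a point $z$ with $E(z,s)\geq\rho+\beta$. Then $E(x,t)\geq\rho+g$.
\end{lemma}

\begin{proof}
Suppose that some competitor satisfies $w-w(x)<(\rho+g)t$ on $\oB_t(x)$. Take $n=t/r$ successive $r$-steps $x=x_0,x_1,\dots,x_n$. If $|x_n-x|\leq t-r$, one more step is possible, and the total gain is at least $(\rho-g)(t+r)\geq(\rho+g)t$. Hence $|x_n-x|>t-r$.

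Let $e$ be the direction of $x_n-x$. Since $|x_n-x_j|\leq t-jr$, we have $(x_j-x)\cdot e\geq(j-1)r$. Together with $|x_j-x|\leq jr$, this gives
\[
|x_j-(x+jre)|^2\leq2jr^2\leq(\theta s)^2\qquad\text{for }j\leq n/2.
\]
So there are $j\leq n/2$ and $z$ with $|z-x_j|\leq3\theta s$ and $E(z,s)\geq\rho+\beta$. Follow the path to $x_j$, jump to $z$, take one $s$-step, and then take $r$-steps of total length $t-jr-(1+3\theta)s$. All the balls used lie in $B_t(x)$. The gain is at least
\[
(\rho-g)\big(t-(1+3\theta)s\big)-3L\theta s+(\rho+\beta)s\geq(\rho-g)t+\tfrac12\beta s.
\]
Since $2gt\leq\rho r\leq\rho\theta s\leq\beta s/2$, this is a contradiction.
\end{proof}

\begin{lemma}\label{improve}
There are $\ell\in\NN$ and $c_1,C_1>0$, depending only on $\rho,\beta,L,\theta,d$, with the following property. Let $N\in\NN$ and $R=N\ell t$. Let $Z\subseteq\RR^d$ be a random set for which the events $A_y=\{Z\cap\oB_{\theta s/2}(y)=\emptyset\}$ satisfy:
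\begin{enumerate}
\item[(i)] $\PP[A_y]\leq1-C_1m^{-1}\log m$ for every $y$;
\item[(ii)] for all $y_0\in\RR^d$ and $l\geq s$, we have $|\PP[A\cap A']-\PP[A]\PP[A']|\leq\zeta$ whenever $A\in\sigma(A_y:|y-y_0|\leq l)$ and $A'\in\sigma(A_y:|y-y_0|\geq7l)$.
\end{enumerate}
Then, outside an event of probability at most $2^{-N}+C(m,N)\zeta$, the conditions
\[
E(\cdot,r)\geq\rho-c_1m^{-2}\ \text{ on }\oB_{2R},\qquad E(\cdot,s)\geq\rho+\beta\ \text{ on }Z
\]
imply that $E(\cdot,R)\geq\rho+c_1m^{-2}$ on $\oB_R$. The constant $C(m,N)$ does not depend on $r$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil40\sqrt d\,L/\rho\rceil$, and define $c_1$ by $c_1m^{-2}=g/(4\ell)$.

\underline{Step 1: poor cubes.} Consider the cubes $z+[0,t)^d$ with corners $z\in t\ZZ^d$. Among the segments of length $t/2$ that start in a given cube, choose at most $(Cm)^{2d}$ so that every other one is within Hausdorff distance $\theta s/2$ of a chosen one. On each chosen segment, mark at least $m/20$ points with spacing $10s$. Call the cube \emph{poor} if, for some chosen segment, $A_y$ occurs at all its marked points. By (i), and by (ii) with $l=s$,
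\[
\PP[\text{the cube is poor}]\leq(Cm)^{2d}\big(m^{-C_1/20}+m\zeta\big)\leq\big(4(10\ell)^d\big)^{-2}+C(m)\zeta,
\]
provided $C_1$ is large.

\underline{Step 2: chains.} A \emph{chain} is a sequence of $N$ cubes whose corners are pairwise at least $18\sqrt d\,t$ apart, with consecutive corners at most $2\ell t$ apart and the first corner in $\oB_{2R}$. There are at most $(10\ell)^{dN}$ chains, and each has $2^N$ subsets. The marked points of a cube lie within $2\sqrt d\,t$ of its corner, so (ii) with $l=2\sqrt d\,t$ applies to the cubes of a chain. Hence the probability that some chain contains at least $N/2$ poor cubes is at most $2^{-N}+C(m,N)\zeta$. We discard this event.

\underline{Step 3: the gain.} Let $|x|\leq R$, let $w$ be a competitor for $E(x,R)$, and take $t$-steps $x=x_0,\dots,x_{N\ell}$. By \eqref{mono}, each gains at least $(\rho-g/(4\ell))t\geq\rho t/2$. Since $w$ is $L$-Lipschitz, $|x_i-x_j|\geq\rho t|i-j|/(2L)$. So the cubes containing $x_0,x_\ell,\dots,x_{(N-1)\ell}$ form a chain, and at least $N/2$ of them are not poor. By Lemma \ref{straight}, the steps from the corresponding points gain at least $(\rho+g)t$. The total gain is at least $(\rho-\frac g{4\ell}+\frac g{2\ell})R$.
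\end{proof}

\section{The proof of the alternative between ascent and descent}

Inequality \eqref{sum} says that one of the two rates is positive, but which one may depend on $x$, $r$ and $\omega$. In this section we remove that dependence.

\subsection{The base case}

\begin{proposition}\label{base}
Assume $\alpha(r)\to0$. There are a sequence $r_k\to\infty$ and $1$-Lipschitz functions $G^\pm_{a,\Lambda}:\RR^d\to[0,1]$, indexed by $a\in\QQ$ and $\Lambda\in\NN$, such that
\begin{equation}\label{low}
\lim_{k\to\infty}\PP\Big[\inf_{|x|\leq r_k}E^\pm_{a,\Lambda}(x,r_k,p)<G^\pm_{a,\Lambda}(p)-\eta\Big]=0\qquad(p\in\RR^d,\ \eta>0),
\end{equation}
and $G^-_{a,\Lambda}+G^+_{b,\Lambda}\geq\delta_0(b-a,\Lambda)$ on $\RR^d$ whenever $a<b$.
\end{proposition}

\begin{proof}
\underline{Step 1: a maximal family.} Write $\iota=(\pm,a,\Lambda)$, and let $(\iota_i,p_i)_{i\geq1}$ enumerate the pairs with $p_i\in\QQ^d$. Consider all families $G=(G^\iota)$ of $1$-Lipschitz functions with values in $[0,1]$ that satisfy \eqref{low} along some sequence. The zero family is one of them. It is enough to check \eqref{low} for rational $p$ and $\eta$. So, by a diagonal argument, these families form a compact set for pointwise convergence. Choose one that maximizes $\sum_i2^{-i}G^{\iota_i}(p_i)$, and a corresponding sequence $r_k$. By \eqref{mono}, stationarity and a union bound, \eqref{low} also holds along $(nr_k)_k$ for each $n\in\NN$.

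We claim that if $G^\iota(p)<1$ and $\eta>0$, then
\begin{equation}\label{max}
\inf_{n\in\NN}\ \liminf_{k\to\infty}\PP\Big[\inf_{|x|\leq nr_k}E^\iota(x,nr_k,p)<G^\iota(p)+\eta\Big]>0.
\end{equation}
Otherwise there is a diagonal sequence of scales $n_ir_{k_i}$ along which \eqref{low} holds and the probability in \eqref{max} tends to zero. Along it, $G^\iota$ can be replaced by
\[
\max\big\{G^\iota,\ \min\{1,G^\iota(p)+\eta\}-|\cdot-p|\big\},
\]
contrary to maximality. Since $E^\iota\geq|p|-\Lambda$, it follows from \eqref{max} that $G^\iota(p)=1$ for $|p|\geq\Lambda+1$.

\underline{Step 2: the lower bound on the sum.} Fix $a<b$ and $\Lambda$, and drop them from the notation. If $G^-+G^+<\delta_0$ somewhere, then by continuity there is $p$ with
\[
0<G^-(p)+G^+(p)<\delta_0.
\]
The two signs play the same role, so suppose $\rho:=G^-(p)>0$. We apply Lemma \ref{improve} to $E^-(\cdot,\cdot,p)$ with $\beta=\delta_0$, $r=r_k$ and
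\[
Z=\{z:E^+(z,s,p)<2\delta_0\}.
\]
By \eqref{sum}, $E^-(\cdot,s,p)\geq\rho+\beta$ on $Z$ for large $k$. By \eqref{max}, $\liminf_k\PP[Z\cap\oB_s\neq\emptyset]$ has a positive lower bound that does not depend on $m$. Covering $\oB_s$ by balls of radius $\theta s/2$ and using stationarity, we get such a bound for $\liminf_k(1-\PP[A_y])$ as well. So we can fix $m$ such that (i) holds for large $k$. Since $A_y\in\cF(B_{3s/2}(y))$, condition (ii) holds with $\zeta=\sup_{l\geq s}\alpha(l)$, which tends to zero as $k\to\infty$.

The required bound on $E^-(\cdot,r_k,p)$ holds with probability tending to one, by \eqref{low}. Hence, for every $N$, with $R=N\ell m^2\theta^{-2}r_k$,
\[
\limsup_{k\to\infty}\PP\Big[\inf_{|x|\leq R}E^-(x,R,p)<\rho+c_1m^{-2}\Big]\leq2^{-N}.
\]
This contradicts \eqref{max}.
\end{proof}

\subsection{The inductive steps}
In this subsection we assume \eqref{M} with $\kappa>3d$. We fix rationals $a<b$ and $\Lambda\in\NN$. We write $E^-,\cU$ for $E^-_{a,\Lambda},\cU_{a,\Lambda}$, and $E^+,\cV$ for $E^+_{b,\Lambda},\cV_{b,\Lambda}$.

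\subsubsection{Some preparations}

\begin{definition}
A \emph{covering} is a finite family of nonempty compact connected sets $O_1,\dots,O_n$ of slopes, called pieces, whose union contains $\oB_\Lambda$, with a sign attached to each piece. We put $E_i(x,r)=\min_{q\in O_i}E^\pm(x,r,q)$, using the sign of $O_i$. The covering is \emph{admissible} if, for some $\delta>0$,
\begin{equation}\label{adm}
\liminf_{r\to\infty}\PP\Big[\min_i\inf_{|x|\leq r}E_i(x,r)<2\delta\Big]=0.
\end{equation}
\end{definition}

Admissible coverings exist. Indeed, cover $\oB_\Lambda$ by closed balls of radius $\delta_0/8$, and use Proposition \ref{base} to give each a sign for which $G^\pm\geq\delta_0/2$ at its center. \emph{We fix an admissible covering with the least number $n$ of pieces}, and a corresponding $\delta\leq1$. Pieces of the same sign are disjoint, since otherwise they could be merged.

Since $\kappa>3d$, we can choose $k_1>1$ and $k_2$ with $2dk_1<k_2<\kappa-dk_1$. Put
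\[
M_j=\lceil j^{k_1}\rceil,\qquad\eta_j=j^{-(1+k_1)/2},\qquad\pi_j=j^{-k_2}.
\]
Then $\sum\eta_j<\infty$ and $\eta_jM_j\to\infty$. For a large integer $J$, we define scales $R_j$ and thresholds $\delta_j$, $j\geq J$, by
\[
R_{j+1}=M_jR_j,\qquad\delta_J=2\delta,\qquad\delta_{j+1}=(1-\eta_j)\delta_j,
\]
and we consider the statements
\begin{equation}\label{I}
\PP\Big[\min_i\inf_{|x|\leq R_j}E_i(x,R_j)<\delta_j\Big]\leq\pi_j.\tag{$\mathrm I_j$}
\end{equation}
By \eqref{adm}, we may choose $R_J\geq e^J$ so that $(\mathrm I_J)$ holds. For large $J$ we have $R_j\geq e^j$ and $\delta_j\geq\delta$ for all $j\geq J$.

\begin{proposition}\label{ind}
For some large $J$, the statement \eqref{I} holds for all $j\geq J$.
\end{proposition}

We argue by contradiction, and keep the following setting until the proof is complete. For every large $J$, there is $j\geq J$ such that $(\mathrm I_j)$ holds and $(\mathrm I_{j+1})$ fails. Write
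\[
r=R_j,\qquad R=R_{j+1},\qquad\eta=\eta_j,\qquad t=\sqrt{\eta rR}.
\]
All limits are taken as $J\to\infty$. Thus $r/t\to0$ and $t/(\eta R)\to0$. Call a point $x$ a \emph{defect} if $\min_iE_i(x,r)<\delta_j$. Put
\[
P_i=\PP\Big[\inf_{|x|\leq R}E_i(x,R)<\delta_{j+1}\Big],\qquad P_*=\max_iP_i\geq\pi_{j+1}/n.
\]
We pass to a subsequence along which each $P_i/P_*$ converges. The piece $O_i$ is \emph{stable} if the limit is zero, and \emph{unstable} otherwise. At least one piece is unstable.

\begin{lemma}\label{pair}
For fixed $A\geq1$, the probability that $\oB_{AR}$ contains two defects more than $10r$ apart is $o(P_*)$.
\end{lemma}

\begin{proof}
Cover $\oB_{AR}$ by $CM_j^d$ balls $\oB_r(y)$. The event that $\oB_r(y)$ contains a defect lies in $\cF(B_{2r}(y))$ and has probability at most $\pi_j$. The event that $\oB_{AR}\setminus B_{9r}(y)$ contains a defect lies in $\cF(\RR^d\setminus B_{4r}(y))$ and has probability at most $CM_j^d\pi_j$. So the probability in question is at most
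\[
CM_j^{2d}\pi_j^2+CM_j^d\alpha(2r)\leq C\big(j^{2dk_1-2k_2}+j^{dk_1-\kappa}\big)=o(\pi_{j+1}).\qedhere
\]
\end{proof}

\subsubsection{A failure of the induction produces a cone}
Convex bodies whose support functions are $C^2$ away from the origin are dense among compact convex sets in the Hausdorff metric \cite[Section 3.4]{Sch}. By Blaschke's selection theorem, there is therefore a \emph{finite} family $\mathcal K$ of such bodies with the following property. For every nonempty compact convex set $D\subseteq\oB_\Lambda$, some $K\in\mathcal K$ satisfies
\begin{equation}\label{net}
D\subseteq\operatorname{int}K,\qquad K\subseteq D+\oB_{\delta/4}.
\end{equation}
An \emph{enclosure} of $O_i$ is a pair $(K,i')$ such that $K\in\mathcal K$, the pieces $O_i$ and $O_{i'}$ have opposite signs, and
\begin{equation}\label{encl}
O_i\subseteq K\subseteq\oB_\Lambda,\qquad\partial K\subseteq O_{i'}+\oB_{\delta/4},\qquad O_i+\oB_\delta\subseteq\conv O_{i'}.
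\end{equation}

In the next two lemmas we take $O_i$ to have the sign $-$. The case of the sign $+$ is obtained by replacing $(\cU,\cV,p)$ with $(-\cV,-\cU,-p)$. Put $\psi_K(y)=\min_{q\in K}q\cdot y$. A \emph{$K$-tip} is a defect $z$ for which some $u\in\cU(B_t(z))$ satisfies
\begin{equation}\label{tip}
u(y)-u(z)\leq\psi_K(y-z)+\delta_0t\qquad\text{on }\oB_t(z).
\end{equation}

\begin{lemma}\label{cone}
Let $O_i$ be unstable. Along a further subsequence, there are $c>0$ and a fixed enclosure $(K_i,i')$ of $O_i$ such that $\oB_{2R}$ contains a $K_i$-tip with probability at least $cP_*$.
\end{lemma}

\begin{proof}
There are finitely many enclosures. By Lemma \ref{pair}, it suffices to prove the following deterministic claim for large $J$. If $E_i(x,R)<\delta_{j+1}$ for some $|x|\leq R$, and any two defects in $\oB_{2R}$ are at most $10r$ apart, then $\oB_{2R}$ contains a $K$-tip for some enclosure $(K,i')$. Suppose that the claim has counterexamples for a sequence $J\to\infty$.

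\underline{Step 1: an almost maximum at a defect.} Choose $p\in O_i$ and $u\in\cU(B_R(x))$ such that $w(y)=u(y)-p\cdot y$ satisfies
\begin{equation}\label{fail}
w-w(x)<(1-\eta)\delta_jR\qquad\text{on }\oB_R(x).
\end{equation}
The function $w$ is $L$-Lipschitz with $L$ independent of $J$. Take $r$-steps from $x$. A step from a point that is not a defect gains at least $\delta_jr$. By \eqref{fail}, the path reaches a first defect $z$ after $k$ steps, where
\[
w(z)-w(x)\geq\delta_jkr,\qquad kr<(1-\eta)R.
\]
We assert that
\begin{equation}\label{peak}
w\leq w(z)+10Lr\qquad\text{on }\oB_{\eta R/2}(z).
\end{equation}
Indeed, all defects in $\oB_R(x)$ satisfy this inequality. So the $r$-steps from a point that violates it never meet a defect. We can take $k'$ such steps, where $k'$ is the largest integer with $kr+\eta R/2+k'r\leq R$. The total gain over $w(x)$ is then at least $\delta_j(R-\eta R/2-r)$. For large $J$ this contradicts \eqref{fail}.

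\underline{Step 2: the blow-up.} Along a subsequence, $p\to p_\infty\in O_i$, and the functions $t^{-1}(u(z+ty)-u(z))$ converge locally uniformly on $\RR^d$ to a $\Lambda$-Lipschitz function $U(y)$ with $U(0)=0$. Put
\[
K_\infty=\{q:\ U(y)\leq q\cdot y\text{ for all }y\in\RR^d\}.
\]
This is a compact convex subset of $\oB_\Lambda$, and it contains $p_\infty$ by \eqref{peak}.

Let $q\in K_\infty$ belong to any piece of sign $-$, and let $y\neq0$. From $z+ty$, take $\lfloor t|y|/r\rfloor-10$ successive $r$-steps for the slope $q$. None of them starts at a defect, so each gains at least $\delta r$. In the limit we obtain a point $y'$ with
\[
U(y)-q\cdot y+\delta|y|\leq U(y')-q\cdot y'\leq0.
\]
Since $y$ is arbitrary, $\oB_\delta(q)\subseteq K_\infty$.

\underline{Step 3: the enclosure.} By Step 2, $O_i\cap K_\infty$ is nonempty, open and closed in $O_i$. Hence $O_i+\oB_\delta\subseteq K_\infty$. Also, $\partial K_\infty$ meets no piece of sign $-$, so it is covered by the pieces of sign $+$. These are compact and disjoint, and $\partial K_\infty$ is connected because $d\geq2$. Thus $\partial K_\infty$ lies in a single piece $O_{i'}$ of sign $+$, and $K_\infty\subseteq\conv O_{i'}$.

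Choose $K$ by \eqref{net} for $D=\{q:\oB_{\delta/4}(q)\subseteq K_\infty\}$. Then $O_i\subseteq K\subseteq K_\infty$. The boundary of $K$ lies in $K_\infty\setminus D$, hence within $\delta/4$ of $\partial K_\infty$. So $(K,i')$ is an enclosure. Finally, $U\leq\psi_K$, so \eqref{tip} holds for large $J$ in our subsequence. This is a contradiction.
\end{proof}

\subsubsection{The cones change the sign of a piece}
We fix the subsequence and the enclosures given by Lemma \ref{cone} for all unstable pieces. For an integer $N\geq8$, put
\[
S=N\big\lceil P_*^{-1/d}\big\rceil R,\qquad\text{so that}\qquad N^d\leq(S/R)^dP_*\leq(2N)^d.
\]
For fixed $N$, a union bound shows that, with probability tending to one,
\begin{equation}\label{stable}
E_l(\cdot,R)\geq\delta\ \text{ on }\oB_{2S}\quad\text{for every stable piece }O_l.
\end{equation}

\begin{lemma}\label{fill}
Let $O_i$ be unstable, and suppose that $O_{i'}$ is stable. Then
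\[
\lim_{N\to\infty}\limsup_{J\to\infty}\PP\Big[\inf_{|x|\leq S}\ \min_{q\in K_i}E^+(x,S,q)<\delta/8\Big]=0.
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi_{K_i}$. For $y\neq0$ we have $D\psi(y)\in\partial K_i$ and $|D^2\psi(y)|\leq C/|y|$. So we can fix $A>10$ such that
\begin{equation}\label{taylor}
|\psi(y+h)-\psi(y)-D\psi(y)\cdot h|\leq\delta s/4\qquad\text{if }|h|\leq s,\ |y|\geq As.
\end{equation}
Put $\theta_0=\delta/(16\Lambda)$.

\underline{Step 1: a likely event.} Besides \eqref{stable}, we require two properties.
\begin{enumerate}
\item[(a)] No two defects in $\oB_{2S}$ are at a distance in $(10r,AR]$.
\item[(b)] Every point of $\oB_S$ is within $\theta_0S$ of a $K_i$-tip.
\end{enumerate}
By Lemma \ref{pair} and a union bound, (a) fails with probability $o(1)$ for fixed $N$.

For (b), it suffices to find a tip in each of a bounded number of fixed balls of radius $\theta_0S/2$. For large $N$, each of them contains at least $cN^d/P_*$ balls $\oB_{2R}(y)$ with centers at least $10R$ apart. The presence of a tip in $\oB_{2R}(y)$ is an event of $\cF(B_{3R}(y))$. Let $b_k$ be the probability that the first $k$ of these balls contain no tip. By Lemma \ref{cone},
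\[
b_{k+1}\leq(1-cP_*)b_k+\alpha(3R),\qquad\text{so}\qquad b_k\leq e^{-ckP_*}+\frac{\alpha(3R)}{cP_*}.
\]
Since $\alpha(3R)=o(P_*)$, property (b) fails with probability at most $Ce^{-cN^d}+o(1)$.

\underline{Step 2: descent below the cone.} Assume \eqref{stable}, (a) and (b). Let $|x|\leq S$ and $v\in\cV(B_S(x))$, and take a tip $z$ with $|z-x|\leq\theta_0S$. The function
\[
f(y)=v(y)-v(z)-\psi(y-z)
\]
is $2\Lambda$-Lipschitz and vanishes at $z$. By \eqref{sep} and \eqref{tip}, there is $y_0\in\oB_t(z)$ with $f(y_0)\leq-3\delta_0t$.

Let $y$ be any point with $f(y)\leq-3\delta_0t$ and $B_R(y)\subseteq B_S(x)$. Then $|y-z|\geq Ar$ for large $J$. Put $s=r$ if $|y-z|\leq AR$, and $s=R$ otherwise. In both cases $|y-z|\geq As$. We also have $E_{i'}(y,s)\geq\delta$. In the first case this follows from (a), because $z$ is a defect, and in the second case from \eqref{stable}. By \eqref{encl},
\[
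E^+\big(y,s,D\psi(y-z)\big)\geq3\delta/4.
\]
Together with \eqref{taylor}, this gives $y'\in\oB_s(y)$ with $f(y')\leq f(y)-\delta s/2$.

Iterate from $y_0$ until the lengths $s$ add up to at least $S/2$. This is possible because $\theta_0S+t+S/2+R\leq S$. We reach a point $y\in\oB_S(x)$ with $f(y)\leq-\delta S/4$. For $q\in K_i$ we have $q\cdot(y-z)\geq\psi(y-z)$, and therefore
\[
v(y)-v(x)-q\cdot(y-x)\leq f(y)+2\Lambda\theta_0S\leq-\delta S/8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind}]
For each stable piece $O_l$, form the set
\[
\widetilde O_l=(O_l+\oB_{\delta/4})\cup\bigcup\{K_i:\ O_i\text{ is unstable and }i'=l\},
\]
and give it the sign of $O_l$. It is compact, and it is connected by \eqref{encl}.

These sets cover $\oB_\Lambda$. Indeed, start from an unstable piece $O_i$ and follow the map $i\mapsto i'$. By \eqref{encl}, the convex hulls of the pieces strictly increase, so we arrive at a stable piece. If $O_k$ is the last unstable piece on the way, then $O_i\subseteq\conv O_k\subseteq K_k\subseteq\widetilde O_{k'}$.

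By \eqref{stable} and \eqref{mono}, the rates of $O_l+\oB_{\delta/4}$ at scale $S$ are at least $3\delta/4$ on $\oB_S$, with probability tending to one. Lemma \ref{fill} handles the sets $K_i$. Letting $J\to\infty$ and then $N\to\infty$, we find that the new covering satisfies \eqref{adm} with $\delta/16$ in place of $\delta$. It has fewer than $n$ pieces, since some piece is unstable. This contradicts the minimality of $n$.
\end{proof}

\subsection{A summary}
Let $\cE\subseteq(0,1]$ accumulate at $0$. For a given $\omega$, we say that $(\mathrm P^\pm_{a,p})$ holds along $\cE$ if there is $\delta>0$ such that
\[
\liminf_{\cE\ni\epsilon\to0}E^\pm_{a,\Lambda(p)}\Big(\frac x\epsilon,\frac\tau\epsilon,p\Big)\geq\delta\qquad\text{for all }x\in\RR^d,\ \tau>0.
\]

\begin{proposition}\label{alt}
Assume $\alpha(r)\to0$. There is a deterministic set $\cE$ such that, for every $p\in\RR^d$ and all rationals $a<b$, either $(\mathrm P^-_{a,p})$ holds almost surely along $\cE$, or $(\mathrm P^+_{b,p})$ does. Under \eqref{M} with $\kappa>3d$, one can take $\cE=(0,1]$.
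\end{proposition}

\begin{proof}
We use the notation of the proof of Proposition \ref{base}. After thinning out the sequence $r_k$, with probability at least $1-2^{-k}$ we have
\[
E^{\iota_i}(x,r_k,p_i)\geq G^{\iota_i}(p_i)-1/k\qquad\text{for }|x|\leq k^2r_k,\ i\leq k.
\]
Put $\epsilon_k=1/(kr_k)$. By the Borel-Cantelli lemma and \eqref{mono}, almost surely $\liminf_kE^\iota(x/\epsilon_k,\tau/\epsilon_k,p)\geq G^\iota(p)$ for all $\iota,x,\tau,p$. Since $G^-_{a,\Lambda}+G^+_{b,\Lambda}>0$, the first assertion follows.

For the second, apply Proposition \ref{ind} with $\Lambda=\Lambda(p)$, and let $O_i$ contain $p$. Since $\sum M_j^d\pi_j<\infty$, almost surely, for every $N$, we have $E_i(\cdot,R_j)\geq\delta$ on $\oB_{NR_{j+1}}$ for all large $j$. Choosing $j$ with $R_j\leq\tau/\epsilon<R_{j+1}$ and using \eqref{mono}, we get $E_i(x/\epsilon,\tau/\epsilon)\geq\delta/2$ for all small $\epsilon$.
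\end{proof}

\section{Homogenization}

We now pass from the rates to the equations, by a variant of the perturbed test function method of Evans \cite{E}. All limits in $\epsilon$ are taken along $\cE$.

Given $\eta>0$, choose a smooth function $g$ with bounded derivatives and $|g-u_0|\leq\eta$. For a large constant $C_\eta$, the functions $g\pm(\eta+C_\eta t)$ are a strict classical supersolution and subsolution of \eqref{HJe}. Using them as test functions, with the usual penalization at infinity, gives
\begin{equation}\label{bar}
|u^\epsilon(x,t)-u_0(x)|\leq2\eta+C_\eta t.
\end{equation}
So the upper and lower half-relaxed limits $u^*$ and $u_*$ of $u^\epsilon$ are finite and also satisfy \eqref{bar}.

\begin{lemma}\label{test}
Fix $\omega$ and suppose that $(\mathrm P^-_{a,p})$ holds.
\begin{enumerate}
\item[(i)] Let $\lambda=k\epsilon$ with $k>0$ fixed. Then every locally uniform limit point of $-\lambda v_\lambda(\cdot/\lambda,p)$ is at least $a$ on $\RR^d$.
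\item[(ii)] Let $\varphi$ be smooth, and let $u^*-\varphi$ have a local maximum at $(x_0,t_0)$, where $t_0>0$ and $|D\varphi(x_0,t_0)-p|<1$. Then $\varphi_t+a\leq C_{\Lambda(p)}|D\varphi-p|$ at that point.
\end{enumerate}
Under $(\mathrm P^+_{a,p})$, the limit points in (i) are at most $a$, and $\varphi_t+a\geq-C_{\Lambda(p)}|D\varphi-p|$ at the corresponding local minima of $u_*-\varphi$.
\end{lemma}

\begin{proof}
We treat the sign $-$, the other being symmetric. The function $W_\lambda=p\cdot x+v_\lambda$ is $\Lambda(p)$-Lipschitz and solves $F[W_\lambda]=-\lambda v_\lambda$.

(i) The functions $z_\lambda=\lambda v_\lambda(\cdot/\lambda)$ are bounded and equi-Lipschitz. Suppose that a limit point $z$ satisfies $z(y_1)>-a$. Let $y_0$ maximize $z-\frac\delta2|\cdot-y_1|$. Then $z(y_0)>-a$ and $z\leq z(y_0)+\frac\delta2|\cdot-y_0|$. For some $\tau>0$, we have $z_\lambda>-a$ on $\oB_\tau(y_0)$ for small $\lambda$ in the subsequence. So $W_\lambda$ is a competitor in the definition of the ascent rate, and
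\[
E^-_{a,\Lambda(p)}(y_0/\lambda,\tau/\lambda,p)\leq\delta/2+o(1).
\]
This contradicts $(\mathrm P^-_{a,p})$.

(ii) Replace $u^\epsilon$ by its upper semicontinuous envelope. Along a subsequence, choose $(x_\epsilon,t_\epsilon)\to(x_0,t_0)$ with $u^\epsilon(x_\epsilon,t_\epsilon)\to u^*(x_0,t_0)$. The derivatives of $\varphi$ below are taken at $(x_0,t_0)$. The function
\[
U(x,t)=\epsilon^{-1}u^\epsilon(\epsilon x,\epsilon t)-\varphi_tt
\]
satisfies $U_t+F[U]\leq-\varphi_t$. Fix a small $\tau>0$, put $\lambda=\epsilon/\tau^2$, and consider the cylinder of radius $\tau/\epsilon$ centered at $(x_\epsilon,t_\epsilon)/\epsilon$. There $F[W_\lambda]\geq a-o(1)$ by (i), and $|v_\lambda|\leq C\tau^2/\epsilon$ by \eqref{bd}. By Taylor's formula for $\varphi$, the function $U-W_\lambda$ exceeds its value at the center by at most
\[
\big(|D\varphi-p|+C\tau+o(1)\big)\tau/\epsilon.
\]
Apply Lemma \ref{comp}, and let $\epsilon\to0$ and then $\tau\to0$.
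\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Take $\cE$ from Proposition \ref{alt}. Define $\oH(p)$ as the supremum of the rationals $a$ such that, almost surely, every limit point of $-\epsilon v_\epsilon(\cdot/\epsilon,p)$ is at least $a$. By \eqref{bd}, $\oH$ obeys the stated bounds.

Let $a,b$ be rational with $\oH(p)<a<b$. By Lemma \ref{test}(i), $(\mathrm P^-_{a,p})$ cannot hold almost surely. So $(\mathrm P^+_{b,p})$ does, and the limit points are at most $b$. This proves \eqref{reg}. In the same way, $(\mathrm P^-_{a,p})$ holds almost surely for every rational $a<\oH(p)$.

For $|p-q|<1$, apply Lemma \ref{comp} in $B_{1/\epsilon}$ to $p\cdot x+v_\epsilon(x,p)$ and $q\cdot x+v_\epsilon(x,q)$. By \eqref{reg}, this gives $\oH(q)-\oH(p)\leq C|p-q|$ with $C$ locally bounded. So $\oH$ is locally Lipschitz.

On a single event of probability one, $(\mathrm P^-_{a,p})$ and $(\mathrm P^+_{b,p})$ hold for all $p\in\QQ^d$ and all rationals $a<\oH(p)<b$. On this event, use Lemma \ref{test} with $p\to D\varphi$ and $a,b\to\oH(D\varphi)$. It shows that, for every $u_0$, the function $u^*$ is a subsolution and $u_*$ is a supersolution of \eqref{HJbar}. By \eqref{bar} and the comparison principle for the coercive first-order equation \eqref{HJbar} (see \cite[Section 2]{DKo}), we have $u^*\leq u_*$. Hence $u^\epsilon\to\overline u$ locally uniformly.
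\end{proof}

\section{A slowly mixing counterexample}

\begin{proof}[Proof of Theorem \ref{T3}]
\underline{Step 1: plates.} Fix $h>0$ such that $\pm H(s\xi_\pm)\geq2h$ for $|s|=1$. All potentials below are $h$-Lipschitz with $|V|\leq h$, so (A1) holds with fixed constants. Fix an integer $\Lambda\geq\max\{\Lambda(0),|\xi_+|,|\xi_-|\}$, and let $\delta_0=\delta_0(h/3,\Lambda)$. Choose $w_0>0$ and an even convex function $f\in C^2(\RR)$ with
\[
f(0)=0,\qquad f'=1\ \text{ on }[w_0,\infty),\qquad\nu\Lambda^2f''\leq h/3.
\]
Then $f(\tau)\geq|\tau|-w_0$. The \emph{$\pm$plate} of size $s$ and center $z$ is the set
\[
\{x\in\oB_s(z):\ |\xi_\pm\cdot(x-z)|\leq w_0\}.
\]

For every potential, the plane $v=\xi_+\cdot x$ satisfies $F[v]\geq h$. If $V=h$ on the $+$plate of size $s$ and center $z$, then $v=f(\xi_+\cdot(x-z))$ satisfies $F[v]\geq2h/3$ in $B_s(z)$. In that case $E^+_{2h/3,\Lambda}(z,s,p)\leq w_0/s$ for all $p$ in the segment $[0,\xi_+]$. Write $E^-=E^-_{h/3,\Lambda}$. For large $r$ and $s$, \eqref{sum} gives
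\begin{equation}\label{plate}
\begin{aligned}
E^-(x,r,\xi_+)&\geq\delta_0&&\text{for all }x,\\
E^-(z,s,p)&\geq2\delta_0&&\text{for such }z\text{ and all }p\in[0,\xi_+].
\end{aligned}
\end{equation}
The same bounds hold for $E^+_{-h/3,\Lambda}$, $\xi_-$ and $-$plates on which $V=-h$. To see this, use the subsolutions $\xi_-\cdot x$ and $-f(\xi_-\cdot(x-z))$.

\underline{Step 2: the medium.} Take $\theta,\ell,c_1,C_1$ as in Lemma \ref{improve}, for $\rho=\beta=\delta_0$ and $L=2\Lambda$. The construction proceeds in phases $n\geq n_0$, with $n_0$ large. In phase $n$ we put
\[
m=2^n,\qquad N=8^n,\qquad K=\lceil\Lambda m^2/c_1\rceil,
\]
and we define scales, for the stages $0\leq k<K$, by
\[
s_{n,k}=m\theta^{-2}r_{n,k},\qquad r_{n,k+1}=N\ell m\,s_{n,k},\qquad R_n=r_{n,K},\qquad r_{n+1,0}=2^nR_n.
\]
The first scale $r_{n_0,0}$ is large enough for \eqref{plate}. Each stage multiplies the scale by $C2^{5n}$, so
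\begin{equation}\label{size}
\log R_n\leq Cn4^n.
\end{equation}

Let $Z_{n,k}$ be independent Poisson processes of intensities $An2^{-n}s_{n,k}^{-d}$. If $A$ and then $n_0$ are large, they satisfy (i) of Lemma \ref{improve}. They satisfy (ii) with $\zeta=0$. At each point of $Z_{n,k}$, center a plate of size $s_{n,k}$, with sign $+$ for even $n$ and $-$ for odd $n$. Let $\Gamma_{n,k}$ be the union of these plates, and put
\[
\chi_{n,k}=h\max\{1-\dist(\cdot,\Gamma_{n,k}),-1\}.
\]
Start from $V=0$ and go through the stages in order. Replace $V$ by $\max\{V,\chi_{n,k}\}$ if $n$ is even, and by $\min\{V,-\chi_{n,k}\}$ if $n$ is odd. Let $V_n$ be the potential at the end of phase $n$.

A plate affects only the points within distance $2$ of it. For $1\leq r\leq3s_{n,k}$, the expected number of plates of stage $(n,k)$ within distance $2$ of $B_r$ is at most
\begin{equation}\label{count}
Cn2^{-n}\,r/s_{n,k}.
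\end{equation}
The sizes $s_{n,k}$ grow at least geometrically, so these bounds are summable. Hence $V_n$ is almost surely eventually constant on each ball. Its limit $V$ is stationary, $h$-Lipschitz and bounded by $h$.

\underline{Step 3: mixing.} Let $r$ be large, and let $n$ be the first phase that uses a size at least $r/3$. A plate within distance $2$ of both $B_r$ and $\RR^d\setminus B_{2r}$ has size at least $r/3$. By \eqref{count}, such a plate exists with probability at most $Cn2^{-n}$. If all such plates are deleted, the restrictions of the potential to the two sets depend on disjoint parts of the Poisson processes, and so are independent. Thus $\alpha(r)\leq Cn2^{-n}$. Since $r\leq3R_n$, \eqref{size} gives $\log r\leq Cn4^n$. So \eqref{M} holds for every $\kappa<\frac12$.

\underline{Step 4: the effect of one phase.} Let $n$ be even, and compute the rates with the potential $V_n$. It equals $h$ on every plate of phase $n$. Put $p_k=(1-k/K)\xi_+$, so that $|p_{k+1}-p_k|\leq c_1m^{-2}$. We claim that, outside an event whose probability is summable in $n$,
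\begin{equation}\label{slide}
E^-(x,r_{n,k},p_k)\geq\delta_0\qquad\text{for }|x|\leq\big(n^2+3(K-k)\big)R_n,\quad0\leq k\leq K.
\end{equation}
For $k=0$, this is the first bound in \eqref{plate}. To pass from $k$ to $k+1$, apply translates of Lemma \ref{improve} with $r=r_{n,k}$, $p=p_k$ and $Z=Z_{n,k}$. By the second bound in \eqref{plate}, they give $E^-(x,r_{n,k+1},p_k)\geq\delta_0+c_1m^{-2}$ on the next ball. Since the rate is $1$-Lipschitz in $p$, \eqref{slide} follows for $k+1$. By \eqref{size}, at most $e^{Cn4^n}$ applications of the lemma are needed in the whole phase. Each fails with probability at most $2^{-8^n}$. This proves the claim.

By \eqref{count}, $V=V_n$ on $B_{2n^2R_n}$ outside an event of probability $Cn^22^{-n}$. So, almost surely, for all large even $n$, the rate for the potential $V$ satisfies
\[
E^-(\cdot,R_n,0)\geq\delta_0\qquad\text{on }\oB_{n^2R_n}.
\]

\underline{Step 5: the conclusion.} Put $\epsilon_n=1/(nR_n)$. The rates are nonincreasing in $\Lambda$. So, by Step 4 and \eqref{mono}, $(\mathrm P^-_{h/3,0})$ holds almost surely along $\{\epsilon_n:n\text{ even}\}$. Let $u^*$ be the upper half-relaxed limit along this sequence. For $a<h/3$ and small $\eta>0$, Lemma \ref{test}(ii) shows that
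\[
u^*(x,t)+at-\eta\sqrt{1+|x|^2}-\frac\eta{2-t}
\]
can attain its maximum over $\RR^d\times[0,2)$ only at $t=0$, where $u^*=0$. Letting $\eta\to0$ and $a\to h/3$ gives $u^*(0,1)\leq-h/3$. The odd phases give $u_*(0,1)\geq h/3$ along $\{\epsilon_n:n\text{ odd}\}$ in the same way.
\end{proof}

\end{document}
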